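\documentclass[a4paper,10pt,leqno]{amsart}
\title[Injectivity of the assembly map and the Novikov Conjecture]
{Injectivity of the assembly map in algebraic $K$-theory and the Novikov Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}

\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\calz}{\mathcal{Z}}
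\newcommand{\bfb}{\mathbf{b}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\bfO}{\mathbf{O}}
\newcommand{\sfD}{\mathsf{D}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\begin{document}

\begin{abstract}
We prove that the assembly map in algebraic $K$-theory is rationally injective for every group and every ring, and split injective if the group has finite cohomological dimension. The Novikov Conjecture on higher signatures follows for every group with a finite classifying space. The main tools are a Mayer--Vietoris argument whose constants do not depend on the number of sets in a cover, and a random construction of covers that works for every finitely generated group.
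\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Here is the result of this paper. Its terms are explained afterwards.

\begin{theorem}[Main Theorem]\label{the:main}
Let $G$ be a discrete group. For an additive $G$-category $\cala$ consider the assembly map
\[
\alpha_\cala\colon \bfK(\cala)_{hG}\to \bfK(\cala\rtimes G).
\]
Then
\begin{enumerate}
\item\label{main:iso} There is a profinite $G$-space $\Omega$ with a $G$-invariant probability measure such that $\alpha_\cala$ is an equivalence for every $\Omega$-linear $\cala$;
\item\label{main:rational} For every $\cala$ the map $\alpha_\cala$ is rationally injective on homotopy groups. In particular, for every ring $R$ and every $n\in\IZ$ it induces an injection
\[
\bigoplus_{p+q=n}H_p(G;\IQ)\otimes K_q(R)\to K_n(RG)\otimes\IQ;
\]
\item\label{main:split} If $BG$ has a finite-dimensional model, then $\alpha_\cala$ has a left inverse for every $\cala$;
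\item\label{main:novikov} If $BG$ has a finite-dimensional model and $H_*(G;\IZ)$ is finitely generated, then $G$ satisfies the Novikov Conjecture. This applies to every group with a finite model for $BG$, and hence to the fundamental group of every closed aspherical manifold.
\end{enumerate}
\end{theorem}

We write $\bfK$ for non-connective algebraic $K$-theory. An \emph{additive $G$-category} is a small additive category with a strict action of $G$ by additive functors. The \emph{crossed product} $\cala\rtimes G$ has the same objects as $\cala$. Its morphisms $A\to A'$ are the finite sums $\sum_g\varphi_g\,g$ with $\varphi_g\colon gA\to A'$, composed by the rule $(\varphi'g')(\varphi g)=(\varphi'\circ g'\varphi)\,g'g$. For the category of finitely generated free $R$-modules with the trivial action, $\alpha_\cala$ is the usual map $BG_+\wedge\bfK(R)\to\bfK(RG)$.

A \emph{profinite $G$-space} is a compact totally disconnected Hausdorff space $\Omega$ with a $G$-action. Let $C(\Omega)$ be its ring of locally constant $\IZ$-valued functions. We call $\cala$ \emph{$\Omega$-linear} if it is a $C(\Omega)$-linear category and $g(f\varphi)=(gf)(g\varphi)$ holds for all $g\in G$, $f\in C(\Omega)$ and all morphisms $\varphi$.

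The \emph{Novikov Conjecture} for $G$ says that the higher signature $\langle \mathcal L(M)\cup f^*x,[M]\rangle$ is an oriented homotopy invariant of $(M,f)$, where $M$ is a closed oriented manifold, $f\colon M\to BG$ is a map and $x\in H^*(BG;\IQ)$. So assertion~\ref{main:novikov} shows, for instance, that every homotopy equivalence between closed aspherical manifolds preserves the rational Pontryagin classes.

Our starting point is the computation of the $K$-theory of Hecke algebras of reductive $p$-adic groups by Bartels and L\"uck~\cite{BLrecipes}. It has two steps. The first is the bijectivity of an assembly map, which rests on the geometry of the Bruhat--Tits building~\cite{BLpadic}. The second is the evaluation of the source by an Atiyah--Hirzebruch spectral sequence, and this works for any group. One therefore wants to know how much of the first step survives without any geometry. For injectivity this is a question of Novikov type, discussed in the introduction of~\cite{BLpadic}. Theorem~\ref{the:main} addresses it for discrete groups, where the Hecke algebra is the group ring. If $G$ is moreover torsionfree, our assembly map is the one of~\cite{BLrecipes}.

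B\"okstedt, Hsiang and Madsen~\cite{BHM} proved assertion~\ref{main:rational} for $R=\IZ$ under the assumption that each $H_p(G;\IZ)$ is finitely generated, see also~\cite{LRRV}. Yu~\cite{Yu17} proved rational injectivity for all groups when $R$ is the ring of Schatten class operators. Split injectivity for general coefficients was known under geometric hypotheses, such as a good compactification~\cite{CP}, finite asymptotic dimension~\cite{Bartels,CG}, or finite decomposition complexity~\cite{Kasprowski,RTY}. The Novikov Conjecture was known for large classes of groups, among them those that embed coarsely into Hilbert space~\cite{STY,Yu00}. To our knowledge the four assertions above are new in the stated generality. For comparison, the Bass trace conjecture has recently been proved for all groups~\cite{OAIBass}, whereas the assembly map for reduced group $C^*$-algebras need not be rationally injective~\cite{OAIBC}. We use neither result.

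The proof of assertion~\ref{main:iso} has an algebraic and a geometric part. In the usual Mayer--Vietoris argument of controlled algebra each cut multiplies the propagation by a constant, so one needs a bound on the number of cuts. We replace propagation by the order of nilpotence of the parameter $\tau$ of a Rees construction. A cut then becomes multiplication with one fixed $K$-theory class, which comes from Zariski descent~\cite{TT} on the graded node $xy=0$. Arbitrarily many cuts can be made at once, provided that the \emph{sum} of the speeds of the cutting functions is small. Such functions need not exist on $G$. Theorem~\ref{the:cover} provides them on a contractible space of paths in $G$, for every finitely generated group.

Several devices are borrowed. The transfer to a contractible space on which the group acts up to homotopy follows the proofs of the Farrell--Jones Conjecture~\cite{BLBorel,Wegner}. Theorem~\ref{the:cover} uses exponentially distributed shifts of distance functions~\cite{MPX}, the selection of window extrema~\cite{SWA}, Maurey's random rounding~\cite{Pisier}, and the measurable Lov\'asz Local Lemma~\cite{Bernshteyn,MT}. It was suggested by Papasoglu's work on Uryson width~\cite{Papasoglu}. The passage from \ref{main:iso} to \ref{main:split} is close to an argument of Higson~\cite{Higson}. The passage to signatures uses the map of Weiss and Williams~\cite{WW} from $L$-theory to the Tate construction on $K$-theory.

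The algebraic preparations are in Section~\ref{sec:filtered}, the covers are constructed in Section~\ref{sec:covers}, and the two are combined in Section~\ref{sec:transfer}. The Main Theorem is proved in Section~\ref{sec:proof}. Section~\ref{sec:scope} describes what the method leaves open.

\tableofcontents

\section{Filtered crossed products}\label{sec:filtered}

In Sections~\ref{sec:filtered} to~\ref{sec:transfer} the group $G$ is generated by a finite symmetric set $S$ containing the unit $e$. We write $|g|$ for the word length and $d(g,h)=|g^{-1}h|$.

For a small preadditive category $\calr$ let $\sfD(\calr)$ be the derived $\infty$-category of right $\calr$-modules and $\Perf(\calr)$ its subcategory of compact objects. Then $\bfK(\calr)=\bfK(\Perf(\calr))$. We use that $\bfK$ commutes with filtered colimits, is invariant under idempotent completion, and sends Verdier sequences to cofiber sequences~\cite{BGT13}. It is lax symmetric monoidal~\cite{BGT14}, so a functor that is exact in each variable induces a pairing of $K$-theory spectra. Colimits of spectra are homotopy colimits.

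\subsection{The cofiber of the assembly map}

Let $\Lambda$ be a poset with a $G$-action. We regard $G$-sets as discrete posets. Let $\cala[\Lambda]$ be the additive category of finite sums of pairs $(A,\lambda)$, where the group of morphisms $(A,\lambda)\to(A',\lambda')$ is $\cala(A,A')$ if $\lambda\le\lambda'$ and zero otherwise. It carries the diagonal $G$-action, and it is $\Omega$-linear if $\cala$ is. We write $p_!$ for all functors induced by a map $p$ of $G$-posets.

Right translation gives a second $G$-action on $\cala[G]$, by equivariant functors. For a functor $\bfE$ from ($\Omega$-linear) additive $G$-categories to spectra put
\[
\bfE^{\%}(\cala)=\cofib\bigl(\bfE(\cala[G])_{hG}\to\bfE(\cala)\bigr).
\]
This construction commutes with colimits in $\bfE$. The functor $\cala[G]\rtimes G\to\cala$, $(A,h)\mapsto h^{-1}A$, is an equivariant equivalence. So for $\bfE(\cala)=\bfK(\cala\rtimes G)$ the map above has the form $\bfK(\cala)_{hG}\to\bfK(\cala\rtimes G)$. This is the assembly map $\alpha_\cala$, see~\cite{BR,DL}. We denote its cofiber by $\bfO(\cala)$.

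\begin{lemma}\label{lem:free}
If $Y$ is a free $G$-set, then $\bfO(\cala[Y])\simeq 0$.
\end{lemma}
\begin{proof}
The functor $Y\mapsto\bfK(\cala[Y]\rtimes G)$ sends disjoint unions to sums. For free $Y$ the $G$-set $Y\times G$ is a disjoint union of copies of $Y$, which right translation permutes freely and transitively.
\end{proof}

\subsection{The Rees category}

Let $\calr(\cala)$ be the preadditive category whose objects are pairs $(A,t)$ with $A\in\cala$ and $t\in\IZ$. A morphism $(A,t)\to(A',t')$ is a morphism $\sum\varphi_g\,g$ of $\cala\rtimes G$ such that $\varphi_g=0$ unless $|g|\le t'-t$. Let $\calr'(\cala)$ be the subcategory defined by the stronger condition $2|g|\le t'-t$. In both categories the identity of $A$ gives a morphism $\tau\colon(A,t)\to(A,t+1)$. Thus both are linear over the graded ring $\IZ[\tau]$, and composition with $\tau$ is injective.

Let $\calt(\cala)\subseteq\Perf(\calr(\cala))$ consist of the objects on which some power of $\tau$ is null. It is the thick subcategory generated by the cones of the morphisms $\tau$. Define $\calt'(\cala)\subseteq\Perf(\calr'(\cala))$ in the same way.

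\begin{lemma}\label{lem:rees}
There are equivalences $\bfO(\cala)\simeq\Sigma(\bfK\calt')^{\%}(\cala)\simeq\Sigma(\bfK\calt)^{\%}(\cala)$, where the second is induced by the inclusion $\calr'(\cala)\subseteq\calr(\cala)$.
\end{lemma}
\begin{proof}
Passing to the Verdier quotient by the cones of $\tau$ inverts $\tau$ on mapping spectra. The morphisms $A\to A'$ in $\cala\rtimes G$ are the colimit over $t'$ of the morphisms $(A,t)\to(A',t')$. Hence we have a natural cofiber sequence
\[
\bfK(\calt(\cala))\to\bfK(\calr(\cala))\to\bfK(\cala\rtimes G).
\]
There are no non-zero morphisms that lower $t$, and the objects with fixed $t$ form a copy of $\cala$. By additivity $\bfK(\calr(\cala))\simeq\bigoplus_{t\in\IZ}\bfK(\cala)$. Since $\bfK(\cala[G])_{hG}\to\bfK(\cala)$ is an equivalence, $(\bfK\calr)^{\%}$ vanishes. The same argument applies to $\calr'$, compatibly with the inclusion.
\end{proof}

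\subsection{Objects annihilated by a fixed power of $\tau$}

Put $Q_m=\IZ[\tau]/\tau^m$, and let $\calr/\tau^m$ be the quotient of $\calr=\calr(\cala)$ or $\calr'(\cala)$ by the morphisms divisible by $\tau^m$. Since $\tau$ is injective, $\sfD(\calr/\tau^m)$ is the category of $Q_m$-modules in $\sfD(\calr)$. Therefore a $\IZ[\tau]$-linear derived tensor product between such categories induces a functor modulo $\tau^m$ which commutes with restriction.

Let $\calt'_m(\cala)\subseteq\sfD(\calr'(\cala)/\tau^m)$ consist of the objects whose restriction to $\calr'(\cala)$ is perfect. Restriction gives functors $\calt'_m\to\calt'_{m+1}\to\calt'$, natural in $\cala$.

\begin{lemma}\label{lem:koszul}
The map $\colim_m\bfK(\calt'_m(\cala))\to\bfK(\calt'(\cala))$ is an equivalence.
\end{lemma}
\begin{proof}
The cones of $\tau$ come from $\calt'_1$. So it suffices to show that $\colim_m\calt'_m\to\calt'$ is fully faithful. Let $M,M'\in\calt'_m$ and $Q=Q_m$. For $n\ge2m$ let $C_n$ be the cone of the map of derived $Q$-bimodules $Q\otimes_{\IZ[\tau]}Q\to Q\otimes_{Q_n}Q$. By adjunction the fiber of $\map_{Q_n}(M,M')\to\map_{\IZ[\tau]}(M,M')$ is $\map_Q(C_n\otimes_QM,M')$.

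The periodic resolution of $Q$ over $Q_n$ has the differentials $\tau^m$ and $\tau^{n-m}$. It shows that $H_i(C_n)$ vanishes for $i\le1$ and is $\Tor_i^{Q_n}(Q,Q)$ for $i\ge2$. It also shows that the transition map $H_i(C_{n+m})\to H_i(C_n)$ is divisible by $\tau^m$, hence zero. So each Postnikov truncation of the tower $(C_n)_n$ is pro-zero. The complexes $M$ and $M'$ have bounded homology, so a given homotopy group of $\map_Q(C_n\otimes_QM,M')$ depends only on a fixed truncation of $C_n$. Thus the colimit over $n$ vanishes.
\end{proof}

\subsection{The node}

Let $\caln$ be the preadditive category with object set $\IZ^2$ whose morphisms are the homogeneous elements of $\IZ[x,y]/(xy)$. Here $x$ raises the first coordinate by one and $y$ raises the second. For $r\ge1$ let $\caln_r$ be the full subcategory on
\[
B_r=\{(b,b')\in\IZ^2\mid |b|,|b'|\le r\}.
\]
It is the quotient of the linearization of the poset $B_r$ by all arrows that raise both coordinates.

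Let $\calv^r_x$, $\calv^r_y$ and $\calv^r_{xy}$ be the thick subcategories of $\Perf(\caln_r)$ generated respectively by the cones of the arrows $x$, by the cones of the arrows $y$, and by the total cofibers of the squares spanned by $x$ and $y$. They form a diagram of full inclusions over the poset $\Pi=\{x\leftarrow xy\to y\}$.

\begin{lemma}\label{lem:node}
There are $r\ge1$ and a class $\zeta\in\pi_0\colim_{\kappa\in\Pi}\bfK(\calv^r_\kappa)$ whose image in $K_0(\caln_r)$ is the class of the object $(0,0)$.
\end{lemma}
\begin{proof}
Let $\calv_\kappa\subseteq\Perf(\caln)$ be the union of the $\calv_\kappa^r$. The mapping spectra in both $\calv_y/\calv_{xy}$ and $\Perf(\caln)/\calv_x$ arise from those of $\Perf(\caln)$ by inverting $x$. So the functor between these quotients is fully faithful. After inverting $x$ we have $y=0$, so each object of $\caln$ becomes a retract of the cone of an arrow $y$. Hence the functor is an equivalence up to idempotent completion, and $\colim_\Pi\bfK(\calv_\kappa)\to\bfK(\caln)$ is an equivalence. Both sides are the colimits over $r$ of their versions for $\caln_r$, which gives the claim.
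\end{proof}

We fix $r$ and $\zeta$ for the rest of the paper.

\section{Covers of the space of step functions}\label{sec:covers}

\subsection{The space of step functions}

For $T>0$ let $Z$ be the set of right continuous step functions $z\colon[0,T)\to G$ with finitely many steps. Elements $g_0,\dots,g_n$ and times $0=a_0\le a_1\le\dots\le a_{n+1}=T$ determine the function with value $g_i$ on $[a_i,a_{i+1})$. This identifies $Z$ with the geometric realization of the simplicial set $n\mapsto G^{n+1}$, and we give $Z$ this $CW$-structure. The group $G$ acts by left multiplication. A real function on $Z$ is \emph{tame} if it is continuous, and semialgebraic on each simplex.

The \emph{length} $\ell(z)$ is the sum of the distances $d(g,g')$ over all jumps of $z$ from a value $g$ to a value $g'$. Put
\[
\beta(z)=\sup_{0\le a<T}\bigl(|z(0)|+\ell(z|_{[0,a]})-a\bigr)\ \ge0.
\]
This function is semialgebraic on each simplex. It is lower semicontinuous, because omitting a step does not increase lengths. We have
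\begin{equation}\label{eq:beta}
\beta(gz)\le\beta(z)+|g|,\qquad |z(0)|+\ell(z)\le\beta(z)+T.
\end{equation}
In particular each sublevel set of $\beta$ lies in a finite subcomplex.

For $0\le u\le T$ define $\rho_uz$ to be $e$ on $[0,u)$ and $z(a-u)$ at times $a\ge u$. This is a contraction of $Z$ to the constant function $z_0$ with value $e$. It satisfies $\rho_u\rho_{u'}=\rho_{u+u'}$ and
\begin{equation}\label{eq:flow}
\beta(\rho_uz)\le\max\{0,\beta(z)-u\}.
\end{equation}

The goal of this section is

\begin{theorem}\label{the:cover}
For every $\epsilon>0$ there are natural numbers $T$ and $N$, a profinite $G$-space $\Omega$ with an invariant probability measure, and, for $\omega\in\Omega$, $1\le c\le N$ and $g\in G$, open sets $U_{c,g}(\omega)\subseteq Z$ and tame functions $\theta_c(\omega,-)\colon Z\to[0,1]$ with the following properties.
\begin{enumerate}
\item\label{cover:equi} We have $U_{c,hg}(h\omega)=hU_{c,g}(\omega)$ and $\theta_c(h\omega,hz)=\theta_c(\omega,z)$ for $h\in G$. The restriction of all these data to a finite subcomplex of $Z$ is locally constant in $\omega$;
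\item\label{cover:disjoint} For fixed $c$ and $\omega$ the sets $U_{c,g}(\omega)$ are pairwise disjoint. Their union $U_c(\omega)$ contains the closed support of $\theta_c(\omega,-)$;
\item\label{cover:speed} We have $\sum_{c}|\theta_c(\omega,\rho_uz)-\theta_c(\omega,z)|\le\epsilon u$;
\item\label{cover:cover} If $\ell(z)\le2T$, then for some $c$ the function $\theta_c(\omega,-)$ is equal to $1$ on a neighborhood of $z$.
\end{enumerate}
\end{theorem}

There is no bound on $N$. What matters is that the bound in~\ref{cover:speed} holds for the sum over all $c$.

\subsection{Active elements}

Fix an integer $q\ge\max\{2,|S|\}$, so that balls of radius $n$ have at most $q^n$ elements. Put $C_0=36q^{10}\log q$. Choose, in this order, an integer $n_0\ge32/\epsilon$, a number $\delta\le 1/5$ with $1/\delta\in\IZ_{>0}$ and
\begin{equation}\label{eq:delta}
C_0\,\delta\le q^{-300n_0},
\end{equation}
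and a large multiple $W$ of $n_0$. Put
\[
E=50W,\quad L=3E/\delta,\quad T=10L,\quad k=L/n_0,\quad N=q^{19T}.
\]
The ratio $T/W$ does not depend on $W$.

For $g\in G$ and $a\in[W,T-W]$ consider the averaged distance
\[
D_g(z,a)=W^{-2}\int_{a-W}^{a+W}\bigl(W-|s-a|\bigr)\,d(g,z(s))\,ds.
\]
Let $\xi=(\xi_g)_{g\in G}$ be a family with values in $\{0,\delta,2\delta,\dots,2E\}$. Define
\[
M(z,a)=\max\Bigl\{-E,\ \max_{g\in G,\ a'\in[W,T-W]}\bigl(\xi_g-D_g(z,a')-\delta|a-a'|\bigr)\Bigr\}.
\]
As a function of $a$ this is $\delta$-Lipschitz with values in $[-E,2E]$. Finally let $t_g(z)$ be the maximum of $0$ and of
\[
\max_{a\in[3L,7L]}\ \min\Bigl\{2L-|a-5L|,\ \tfrac L\delta\bigl(\xi_g-D_g(z,a)-M(z,a)+\delta\bigr)\Bigr\}.
\]
We call $g$ \emph{active} for $z$ if $t_g(z)>0$.

\begin{lemma}\label{lem:tents}
The following holds for every $\xi$.
\begin{enumerate}
\item\label{tents:local} Only elements within distance $3E+1$ of a value of $z$ are active or contribute to $M(z,-)$. Each $t_g$ is tame;
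\item\label{tents:speed} We have $|t_g(\rho_uz)-t_g(z)|\le u$;
\item\label{tents:exist} If $\ell(z)\le2T$, then $t_g(z)\ge L/2$ for some $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{tents:local} For any other $g$ we have $\xi_g-D_g(z,a)\le-E-1$ for all $a$. So on each simplex the maxima involve finitely many $g$, and $D_g$ is continuous and piecewise polynomial there. Tameness follows from the Tarski--Seidenberg theorem.

\ref{tents:speed} It suffices to treat $u\le L/2$. Since $\delta L=3E$, the terms with $|a-a'|\ge L$ can be omitted from the definition of $M(z,a)$. Hence $D_g(\rho_uz,a+u)=D_g(z,a)$ and $M(\rho_uz,a+u)=M(z,a)$ for $a\in[3L-u,7L]$. Now use that $2L-|a-5L|$ is $1$-Lipschitz in $a$ and is negative outside $[3L,7L]$.

\ref{tents:exist} The interval of length $L$ centered at $5L$ contains $L/2W$ disjoint open intervals of length $2W$. On one of them, with midpoint $a_0$, the jumps of $z$ have total length at most $40W$. Taking $g=z(a_0)$ we see that $M(z,a_0)\ge-40W>-E$. So $M(z,a_0)=\xi_g-D_g(z,a)-\delta|a_0-a|$ for some $g$ and some $a$ with $|a-a_0|\le L$. As $M$ is $\delta$-Lipschitz, we get $M(z,a)=\xi_g-D_g(z,a)$. Since $|a-5L|\le3L/2$, this gives $t_g(z)\ge L/2$.
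\end{proof}

\subsection{Few elements are active}

\begin{lemma}\label{lem:few}
Let the $\xi_g$ be independent, with $\IP(\xi_g=v)$ proportional to $q^{-2v}$. If $W$ is large enough, then the probability that there is some $z$ with $z(0)=e$ and $\ell(z)\le2T$ for which at least $k$ elements are active is at most $q^{-13T}$.
\end{lemma}
\begin{proof}
Suppose that $z$ is such a function and that $I$ is a set of $k$ active elements. We drop $z$ from the notation. We will replace $z$ by one of at most $q^{16T}$ discrete models and estimate the probability for each model.

\smallskip\noindent\emph{Step 1: Rounding the jump times.}
Interpolate the jumps of $z$ by geodesics. This gives a path $e=g_0,g_1,\dots,g_n$ with steps in $S$ and $n\le2T$, and jump times $0<a_1\le\dots\le a_n<T$. Put $\Phi(s)=W^{-2}\int_s^\infty\max\{0,W-|v|\}\,dv$. Then
\begin{equation}\label{eq:Dg}
D_g(a)=d(g,e)+\sum_{i=1}^n\Delta_i(g)\,\Phi(a_i-a),
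\end{equation}
where $\Delta_i(g)=d(g,g_i)-d(g,g_{i-1})\in\{-1,0,1\}$. We have $|\Phi'|\le1/W$, and $\Phi'$ is $W^{-2}$-Lipschitz.

Divide $[0,T)$ into blocks of length $W$. Let $n_j$ be the number of indices $i$ with $a_i$ in the $j$-th block. Divide this block into $W+n_j$ intervals of equal length $l_j$. Then $l_j\le1$ and $n_jl_j\le W$. A \emph{rounding} replaces each $a_i$ by an endpoint $\tilde a_i$ of the interval containing it. Define $\tilde D_g$ by~\eqref{eq:Dg} with $\tilde a_i$ in place of $a_i$. For fixed $a$ the function $\Phi(\,\cdot-a)$ is constant on all but at most three blocks. Hence every rounding satisfies
\begin{equation}\label{eq:coarse}
|\tilde D_g(a)-D_g(a)|\le3\qquad\text{for all $g\in G$ and all $a$.}
\end{equation}
We claim that for large $W$ some rounding also satisfies
\begin{equation}\label{eq:fine}
|\tilde D_g(a)-D_g(a)|\le\delta\qquad\text{for all $g\in I$ and all $a$.}
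\end{equation}
Choose the $\tilde a_i$ independently at random, with mean $a_i$. Fix $g$ and $a$. Summing over the three relevant blocks we have $\sum_jn_jl_j^2/W^2\le3/W$. By Taylor's formula the mean of $\tilde D_g(a)$ therefore differs from $D_g(a)$ by at most $3/W$. By Hoeffding's inequality $\tilde D_g(a)$ differs from its mean by more than $\delta/4$ with probability at most $2\exp(-\delta^2W/24)$. Apply this to all $g\in I$ and all $a\in W^{-1}\IZ\cap[W,T-W]$. These are at most $kTW$ pairs, which is polynomial in $W$. So for large $W$ some rounding avoids all these deviations. Both $D_g$ and $\tilde D_g$ are $(2T/W)$-Lipschitz in $a$, and $T/W$ is independent of $W$. This proves~\eqref{eq:fine}. How large $W$ has to be does not depend on $z$, $\xi$ or $I$.

\smallskip\noindent\emph{Step 2: Models.}
For $a\in[3L,7L]$ put $\tilde M(a)=\delta\lfloor M(\lfloor a\rfloor)/\delta\rfloor$. Then $|\tilde M-M|\le2\delta$, and the values of $\tilde M$ at consecutive integers differ by $0$ or $\pm\delta$. A \emph{model} consists of the path $(g_i)$, the rounded times $(\tilde a_i)$ and the function $\tilde M$.

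There are at most $q^{2T+1}$ paths. Given the path, there are at most $2^{3T}$ choices for $(n_j)$. There are then $T+n\le3T$ intervals, and at most $2^{5T}$ monotone ways of placing the $a_i$ in them. There are at most $2^{2T}$ choices of endpoints and at most $(L+1)3^T$ choices for $\tilde M$. Altogether there are at most $q^{16T}$ models.

A model determines the set $F$ of elements within distance $3E+1$ of its path, and the numbers
\[
\tilde\vartheta_g=\inf_{a\in[3L,7L]}\bigl(\tilde M(a)+\tilde D_g(a)\bigr).
\]
Define $\vartheta_g$ in the same way from $M$ and $D_g$. By the definition of $M$ we have $\xi_g\le\vartheta_g$ for all $g$, and an active $g$ satisfies $\xi_g>\vartheta_g-\delta$. Using~\eqref{eq:coarse} and~\eqref{eq:fine} we obtain $I\subseteq F$ and
\begin{equation}\label{eq:event}
\xi_g\le\tilde\vartheta_g+4\ \text{ for all }g\in F,\qquad|\xi_g-\tilde\vartheta_g|\le4\delta\ \text{ for all }g\in I.
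\end{equation}

\smallskip\noindent\emph{Step 3: The estimate for one model.}
Fix a model. Put $p_g=\IP(\xi_g>\tilde\vartheta_g+4)$ and $p'_g=\IP(|\xi_g-\tilde\vartheta_g|\le4\delta)$. Write $\IP(\xi_g=v)=\mu q^{-2v}$. Then $1-q^{-2\delta}\le\mu\le4\delta\log q$. Hence $p'_g\le36\delta\log(q)\,q^{-2(\tilde\vartheta_g-4\delta)}$. If $p'_g>0$, then $\tilde\vartheta_g+4\ge0$, and summing the geometric series gives $p_g+q^{-4E}\ge q^{-2(\tilde\vartheta_g+4+\delta)}$. So in all cases
\[
p'_g\le C_0\,\delta\,(p_g+q^{-4E}).
\]
The probability that~\eqref{eq:event} holds for some $I\subseteq F$ with $k$ elements is therefore at most
\[
\sum_{|I|=k}\ \prod_{g\in I}p'_g\prod_{g\in F\setminus I}(1-p_g)
\le(C_0\delta)^k\prod_{g\in F}\bigl((p_g+q^{-4E})+(1-p_g)\bigr)\le3(C_0\delta)^k.
\]
The last inequality holds because $|F|\le(2T+1)q^{3E+1}\le q^{4E}$ for large $W$. Since $T=10n_0k$, we have $(C_0\delta)^k\le q^{-30T}$ by~\eqref{eq:delta}. Summing over the models gives the bound $3q^{-14T}\le q^{-13T}$.
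\end{proof}

\subsection{Construction of the cover}

We use the following form of the Lov\'asz Local Lemma. For infinite groups it is a special case of Bernshteyn's theorem on Bernoulli shifts~\cite{Bernshteyn}, which is based on the Moser--Tardos algorithm~\cite{MT}. For finite groups it follows from the classical Local Lemma by averaging over an orbit.

\begin{theorem}\label{the:LLL}
Let $G$ be a countable group and $\Sigma$ a finite probability space. Let $X\subseteq\Sigma^G$ depend only on the coordinates in a finite set $F$, and suppose that $3\,\IP(X)\,|FF^{-1}|\le1$. Then the closed invariant set $\Sigma^G\setminus\bigcup_{g\in G}gX$ carries a $G$-invariant probability measure.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{the:cover}]
Consider $\omega=(\xi,\gamma)$, where $\xi$ is distributed as in Lemma~\ref{lem:few} and $\gamma\colon G\to\{1,\dots,N\}$ is an independent uniformly random coloring. Let $X$ be the union of the event of Lemma~\ref{lem:few} and the event that $\gamma(g)=\gamma(e)$ for some $g$ with $0<|g|\le6T$. Then $\IP(X)\le2q^{-13T}$. By Lemma~\ref{lem:tents}~\ref{tents:local} the event $X$ depends only on the ball $F$ of radius $6T$, and $|FF^{-1}|\le q^{12T}$. So Theorem~\ref{the:LLL} applies. Let $\Omega$ be the complement of all translates of $X$.

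Let $t^*(z)$ be the $k$-th largest of the numbers $t_g(z)$, taken to be $0$ if fewer than $k$ of them are positive. Let $t_g^*(z)$ be the maximum of $t^*(z)$ and of the $t_h(z)$ with $h\ne g$ and $\gamma(h)=\gamma(g)$. Put $f_g=\max\{0,t_g-t_g^*\}$. At each point fewer than $k$ of the $f_g$ are non-zero, and at most one of each color is non-zero. Define
\[
\theta_c=\sum_{\gamma(g)=c}\min\bigl\{1,\max\{0,8f_g/L-1\}\bigr\}.
\]
Let $U_{c,g}$ be the set $\{f_g>0\}$ if $\gamma(g)=c$, and the empty set otherwise.

Tameness and properties~\ref{cover:equi} and~\ref{cover:disjoint} follow from the construction and Lemma~\ref{lem:tents}~\ref{tents:local}. By Lemma~\ref{lem:tents}~\ref{tents:speed} each $f_g$ changes by at most $2u$ under $\rho_u$. At most $2k$ of them change at all. So the sum in~\ref{cover:speed} is at most $32ku/L\le\epsilon u$.

Suppose that $\omega\in\Omega$ and $\ell(z)\le2T$. Then fewer than $k$ elements are active. They lie within distance $3T$ of $z(0)$ and hence have different colors. So $f_g(z)=t_g(z)$ for all $g$, and~\ref{cover:cover} follows from Lemma~\ref{lem:tents}~\ref{tents:exist}.
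\end{proof}

\section{The transfer}\label{sec:transfer}

In this section we prove

\begin{proposition}\label{pro:null}
For every $m\ge1$ there is a profinite $G$-space $\Omega$ with an invariant probability measure such that the map
\[
(\bfK\calt'_m)^{\%}(\cala)\to(\bfK\calt)^{\%}(\cala)
\]
is null for every $\Omega$-linear $\cala$.
\end{proposition}

Fix $m$, and apply Theorem~\ref{the:cover} with $\epsilon=1/(4rm)$.

\subsection{A family of filtrations}

For $\bfb=(b_c,b'_c)_{c}\in B_r^N$ define
\[
\psi_\bfb(\omega,z)=\beta(z)-m\sum_{c=1}^N\Bigl(b_c\,\theta_c(\omega,z)+b'_c\bigl(1-\theta_c(\omega,z)\bigr)\Bigr).
\]
Let $Z_\bfb(\omega,j)$ be the set of $z$ with $\psi_\bfb(\omega,z)\le j$. These sets grow with $\bfb$. We write $x_c$ and $y_c$ for the arrows of the poset $B_r^N$ that raise $b_c$ and $b_c'$ by one. Note that $x_c$ does not change $\psi_\bfb$ where $\theta_c=0$, that $y_c$ does not change it where $\theta_c=1$, and that $x_cy_c$ lowers it by exactly $m$. Put $H=\{\beta\le T\}$.

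\begin{lemma}\label{lem:sublevel}
\begin{enumerate}
\item\label{sub:finite} The set $Z_\bfb(\omega,j)$ lies in a finite subcomplex independent of $\omega$, and it has the homotopy type of a finite $CW$-complex;
\item\label{sub:range} It is empty for $j<-mrN$ and contractible for $j\ge mrN+T$. For $\bfb=0$ it is empty for $j<0$ and contractible for $j\ge0$;
\item\label{sub:H} The inclusion $Z_\bfb(\omega,j)\cap H\to Z_\bfb(\omega,j)$ is a homotopy equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $|\psi_\bfb-\beta|\le mrN$. By~\eqref{eq:beta} the set lies in a finite subcomplex. It meets each closed simplex in a compact semialgebraic set, and compact semialgebraic pairs can be triangulated. This gives~\ref{sub:finite} and the claims about emptiness. The case $\bfb=0$ follows from~\eqref{eq:flow}.

Fix $\omega$ and write $\psi_\bfb=\beta+\phi+C$, where $C$ is a constant and $\phi(z_0)=0$. Then $|C|\le mrN$. Theorem~\ref{the:cover}~\ref{cover:speed} gives
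\[
|\phi(\rho_uz)-\phi(z)|\le2rm\epsilon u=u/2.
\]
Taking $u=T$ we get $|\phi|\le T/2$.

Suppose $j-C\ge T/2$. Then $Z_\bfb(\omega,j)$ contains $z_0$ and is invariant under all $\rho_u$. Indeed, by~\eqref{eq:flow}, for $u\le\beta(z)$ the function $\beta$ drops by more than $\phi$ can grow, and for $u\ge\beta(z)$ we have $\psi_\bfb(\rho_uz)\le T/2+C$. The set $H$ is invariant as well. So both spaces in~\ref{sub:H} are contractible. If $j-C\le T/2$, then $Z_\bfb(\omega,j)\subseteq H$. This proves the remaining claims.
\end{proof}

\subsection{Labelled chain complexes}

Let $\Lambda$ be the $G$-poset of functions $\lambda$ from subsets of $\{1,\dots,N\}$ to $G$, ordered by extension. Let $U_\lambda(\omega)$ be the intersection of the sets $U_{c,\lambda(c)}(\omega)$ over the domain of $\lambda$. For $J\subseteq\{1,\dots,N\}$ let $\Lambda_J\subseteq\Lambda$ consist of the functions whose domain contains $J$. Restriction is a map of $G$-posets $p^J\colon\Lambda_J\to G^J$, where $G^J$ is discrete. We write $p$ for maps to a point.

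For a poset $Y$ let $\cald(Y)$ be the $C(\Omega)$-linearization of the poset $Y\times\IZ$. We define a complex $V_\bfb$ of right $\cald(\Lambda)$-modules. Its value $V_\bfb(\lambda,j)$ consists of the locally constant functions that assign to $\omega\in\Omega$ a singular chain in
\[
U_\lambda(\omega)\cap Z_\bfb(\omega,-j).
\]
For a singular simplex $\sigma$ of $Z$ and $\omega\in\Omega$ there is a largest pair $(\lambda,j)$ such that $\sigma$ lies in this set. We call $\lambda$ the \emph{label} and $j$ the \emph{weight} of $(\sigma,\omega)$. Both are locally constant in $\omega$. Let $\chi_{\sigma,\lambda,j}\in C(\Omega)$ be the characteristic function of the set where they take the values $\lambda$ and $j$. Then $V_\bfb$ is the direct sum, over all $\sigma$, $\lambda$ and $j$, of the images of $\chi_{\sigma,\lambda,j}$ on the module represented by $(\lambda,j)$. So it is a non-negative complex of projective modules. Let $V_\bfb^J\subseteq V_\bfb$ be the subcomplex of the summands with labels in $\Lambda_J$. We may regard it as a complex over $\cald(\Lambda_J)$.

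Consider a cube in $B_r^N$ spanned by some of the arrows $x_c$ and $y_c$. We write $V_\square$ and $V_\square^J$ for the total cofibers over this cube.

\begin{lemma}\label{lem:kernel}
\begin{enumerate}
\item\label{ker:perfect} Each $p_!V_\bfb$ is perfect over $\cald(\mathrm{pt})$. The augmentation from $p_!V_0$ to the module represented by $0\in\IZ$ is a quasi-isomorphism;
\item\label{ker:x} If the cube involves $x_c$ for all $c\in J$, then $V^J_\square\to V_\square$ is a quasi-isomorphism and $p^J_!V^J_\square$ is perfect over $\cald(G^J)$;
\item\label{ker:y} If in addition the cube involves $y_c$ for all $c$, then $p^J_!V^J_\square$ is acyclic.
\end{enumerate}
\end{lemma}
\begin{proof}
For fixed $(\lambda,j)$ all spaces in question are locally constant in $\omega$, by Lemma~\ref{lem:sublevel}~\ref{sub:finite}. So acyclicity can be checked for each $\omega$ separately.

\ref{ker:perfect} Filter $p_!V_\bfb$ by weight. The graded piece of weight $j$ is given by the relative chains of $\bigl(Z_\bfb(\omega,-j),Z_\bfb(\omega,-j-1)\bigr)$. By Lemma~\ref{lem:sublevel} it is perfect over $C(\Omega)$, and it is contractible for all but finitely many $j$. For $\bfb=0$ only the weight $0$ contributes, and it has the homology of a point.

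For the other assertions we use the following form of excision. Let $(X_v)$ be a cube of subspaces of a space $X$, and let $U\subseteq X$ be open. Suppose that each point outside $U$ has an open neighborhood in which all inclusions of the cube in some one direction are equalities. Then the inclusions $X_v\cap U\to X_v$ induce a quasi-isomorphism on total cofibers of singular chains. To see this, pass to chains subordinate to the cover by $U$ and these neighborhoods. Divide by the chains in $U$ and filter by the dimension of simplices. Each remaining simplex contributes a cube with entries $\IZ$ or $0$ that is constant in one direction, and such a cube has acyclic total cofiber.

\ref{ker:x} Simplices are connected. So by Theorem~\ref{the:cover}~\ref{cover:disjoint} the value $V_\bfb^J(\lambda,j)$ consists of those chains in $V_\bfb(\lambda,j)$ that lie in $U=\bigcap_{c\in J}U_c(\omega)$. Near a point outside $U$ some $\theta_c$ with $c\in J$ vanishes, so the arrows $x_c$ are equalities there. Excision gives the quasi-isomorphism.

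A complex over $\cald(G^J)$ is a family of complexes over $\cald(\mathrm{pt})$ indexed by $G^J$. For $p^J_!V^J_\square$ the direct sum of this family is $p_!V^J_\square\simeq p_!V_\square$, which is perfect by~\ref{ker:perfect}. Hence all members are perfect, and all but finitely many are acyclic.

\ref{ker:y} By the last paragraph it suffices to show that $p_!V_\square$ is acyclic. By Lemma~\ref{lem:sublevel}~\ref{sub:H} we may intersect all sublevel sets with $H$. By~\eqref{eq:beta} and Theorem~\ref{the:cover}~\ref{cover:cover}, near each point of $H$ some $\theta_c$ is equal to $1$, so the arrows $y_c$ are equalities there. Now apply excision with $X=H$ and $U=\emptyset$.
\end{proof}

\subsection{The transfer functor}

Let $\cala$ be $\Omega$-linear. An object $(A,t)$ of $\calr'(\cala)$ determines an additive functor
\[
\cald(\Lambda)\to\calr(\cala[\Lambda]),\qquad(\lambda,j)\mapsto((A,\lambda),t+j),
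\]
through the action of $C(\Omega)$ on $A$. Let $F_\bfb(A,t)$ be the complex of projective $\calr(\cala[\Lambda])$-modules induced from $V_\bfb$ along this functor. Its summands are the images of the idempotents $\chi_{\sigma,\lambda,j}$ on the modules represented by $((A,\lambda),t+j)$.

Let $\varphi g\colon(A,t)\to(A',t')$ be a morphism of $\calr'(\cala)$. We let it act diagonally, by $\varphi g$ on the coefficients and by $\sigma\mapsto g\sigma$ on simplices. This is well defined for the following reason. If $(\sigma,\omega)$ has label $\lambda$ and weight $j$, then $(g\sigma,g\omega)$ has label $g\lambda$ and a weight $j'\ge j-|g|$, by Theorem~\ref{the:cover}~\ref{cover:equi} and~\eqref{eq:beta}. Since $t'-t\ge2|g|$, we get
\[
(t'+j')-(t+j)\ge|g|,
\]
as is required of a morphism in $\calr(\cala[\Lambda])$.

Thus $F_\bfb$ is a $\IZ[\tau]$-linear functor from $\calr'(\cala)$ to complexes of projective modules. It is strictly functorial in $\bfb\in B_r^N$ and natural in $\cala$. We use the same symbol for the derived tensor product
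\[
F_\bfb\colon\sfD(\calr'(\cala))\to\sfD(\calr(\cala[\Lambda])).
\]

An arrow of $B_r^N$ that raises both $b_c$ and $b'_c$ for some $c$ raises every weight by at least $m$. So the map that it induces on $F_\bfb(A,t)$ is divisible by $\tau^m$. Therefore the reductions $F_\bfb/\tau^m$ form a strict functor from $(\calr'(\cala)/\tau^m)\otimes\caln_r^{\otimes N}$ to complexes of projective $\calr(\cala[\Lambda])/\tau^m$-modules. Take the derived tensor product with this functor and then restrict to $\calr(\cala[\Lambda])$. We obtain a functor
\[
P\colon\calt'_m(\cala)\times\Perf(\caln_r)^N\to\sfD(\calr(\cala[\Lambda])),
\]
which is exact in each variable and natural in $\cala$. The map $\tau^m$ is null on its values. Reduction modulo $\tau^m$ commutes with restriction, so
\begin{equation}\label{eq:P}
P(M,\bfb)\simeq F_\bfb(M),
\end{equation}
naturally in $\bfb\in B_r^N$, where on the right $M$ is regarded as a perfect complex over $\calr'(\cala)$. By Lemma~\ref{lem:kernel}~\ref{ker:perfect} the functor $p_!P$ takes values in $\calt(\cala)$, and $p_!P(-,0)$ is naturally equivalent to the canonical functor $\calt'_m(\cala)\to\calt(\cala)$.

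\begin{proof}[Proof of Proposition~\ref{pro:null}]
For $\kappa\in\Pi^N$ put $J(\kappa)=\{c\mid\kappa_c\ne y\}$. If $\kappa\le\kappa'$, then $J(\kappa)\supseteq J(\kappa')$. So the projections make $\kappa\mapsto\calt(\cala[G^{J(\kappa)}])$ a diagram over $\Pi^N$, which maps to the constant diagram $\calt(\cala)$. Define
\[
\calz_\kappa(\cala)=\begin{cases}\calt(\cala[G^{J(\kappa)}])&\text{if $\kappa_c=x$ for some $c$;}\\0&\text{otherwise.}\end{cases}
\]
This is a subdiagram, because the $\kappa$ of the second kind form a downward closed set. In the first case $J(\kappa)$ is non-empty, so $G^{J(\kappa)}$ is a free $G$-set. By Lemmas~\ref{lem:free} and~\ref{lem:rees} we get
\begin{equation}\label{eq:Zvanish}
(\bfK\calz_\kappa)^{\%}(\cala)\simeq0\qquad\text{for all }\kappa.
\end{equation}

Fix $\kappa$ and write $J=J(\kappa)$. The category $\sfD(\calr(\cala[\Lambda_J]))$ is a full subcategory of $\sfD(\calr(\cala[\Lambda]))$. We claim that $P$ maps $\calt'_m(\cala)\times\prod_c\calv^r_{\kappa_c}$ into this subcategory, and that $p^J_!P$ maps it into $\calz_\kappa(\cala)$. It suffices to check this on the generators of the categories $\calv^r_{\kappa_c}$. By~\eqref{eq:P} the value of $P$ on a tuple of generators is the total cofiber of $\bfb\mapsto F_\bfb(M)$ over a cube. This cube involves $x_c$ for all $c\in J$. If no $\kappa_c$ is $x$, it also involves all $y_c$. The total cofiber is an exact functor of the perfect $\calr'(\cala)$-complex $M$, and on an object $(A,t)$ it is induced from $V_\square$. So Lemma~\ref{lem:kernel}~\ref{ker:x} and~\ref{ker:y} show that it lies in the subcategory, and that its image under $p^J_!$ is perfect, and zero in the second case. As $\tau^m$ is null on this image, the claim follows.

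Hence we obtain functors
\[
p^{J(\kappa)}_!P\colon\calt'_m(\cala)\times\prod_{c=1}^N\calv^r_{\kappa_c}\to\calz_\kappa(\cala).
\]
They are natural in $\kappa$ and $\cala$, and they lie over $p_!P$, since they are all restrictions of the single functor $P$ followed by maps that forget labels. Apply $K$-theory and take the colimit over $\Pi^N$. This gives a natural map
\[
\bfK(\calt'_m(\cala))\wedge\Bigl(\colim_{\kappa\in\Pi}\bfK(\calv^r_\kappa)\Bigr)^{\wedge N}\to\colim_{\kappa\in\Pi^N}\bfK(\calz_\kappa(\cala)).
\]
Insert the class $\zeta$ of Lemma~\ref{lem:node} in each of the $N$ factors. We get natural transformations
\[
\bfK\calt'_m\to\colim_{\kappa\in\Pi^N}\bfK\calz_\kappa\to\bfK\calt.
\]
Since $\zeta$ maps to the class of $(0,0)$, their composite is induced by $p_!P(-,0)$, which is the canonical functor. Now apply $(-)^{\%}$. The middle term becomes zero by~\eqref{eq:Zvanish}.
\end{proof}

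\section{Proof of the Main Theorem~\ref{the:main}}\label{sec:proof}

\subsection{Bijectivity}

\begin{proof}[Proof of Theorem~\ref{the:main}~\ref{main:iso}]
Suppose first that $G$ is finitely generated. Let $\Omega$ be the product over all $m$ of the spaces of Proposition~\ref{pro:null}, with the product measure. Let $\cala$ be $\Omega$-linear. By Lemmas~\ref{lem:rees} and~\ref{lem:koszul} the map
\[
\colim_m(\bfK\calt'_m)^{\%}(\cala)\to(\bfK\calt)^{\%}(\cala)\simeq\Sigma^{-1}\bfO(\cala)
\]
is an equivalence. By Proposition~\ref{pro:null} it is zero on homotopy groups. Hence $\bfO(\cala)\simeq0$.

For general $G$ let $\Omega$ be the product of the coinduced spaces $\map_{G'}(G,\Omega_{G'})$, where $G'$ runs through the finitely generated subgroups and $\Omega_{G'}$ is the space just constructed. The product measure is $G$-invariant. Each $G'$ admits an equivariant map $\Omega\to\Omega_{G'}$, so an $\Omega$-linear $G$-category is an $\Omega_{G'}$-linear $G'$-category. The assembly map for $G$ is the filtered colimit of the assembly maps for the groups $G'$, and the claim follows.
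\end{proof}

\subsection{Injectivity}

Let $X=\lim X_i$ be a profinite set with finite $X_i$. Put $\cala_X=\colim\cala^{X_i}$ and $\IS^X=\colim\IS^{X_i}$, where $\IS$ is the sphere spectrum. Since $\bfK$ commutes with finite products and filtered colimits, there is an equivalence
\begin{equation}\label{eq:profinite}
\bfK(\cala_X)\simeq\bfK(\cala)\wedge\IS^X,
\end{equation}
natural in $\cala$ and $X$. If $X$ is a profinite $G$-space with a $G$-map to $\Omega$, then $\cala_X$ is an $\Omega$-linear $G$-category.

\begin{proof}[Proof of Theorem~\ref{the:main}~\ref{main:rational}]
By~\ref{main:iso} and~\eqref{eq:profinite} the composite
\[
\bfK(\cala)_{hG}\xrightarrow{\alpha_\cala}\bfK(\cala\rtimes G)\to\bfK(\cala_\Omega\rtimes G)\simeq(\bfK(\cala)\wedge\IS^\Omega)_{hG}
\]
is induced by the unit $\IS\to\IS^\Omega$. After smashing with $H\IR$ the unit becomes the map of $G$-modules $\IR\to C(\Omega)\otimes\IR$. Integration against the invariant measure is a retraction for this map. So the composite is injective on $\pi_*(-)\otimes\IR$.
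\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}~\ref{main:split}]
Let $BG$ have dimension $n$. Let $J$ run through the non-empty subsets of $\{0,\dots,n\}$ and put $\IS'=\lim_J\IS^{\Omega^J}$. This limit is finite, so it commutes with smash products and homotopy orbits. By~\ref{main:iso} and~\eqref{eq:profinite} we obtain a composite
\begin{equation}\label{eq:descent}
\bfK(\cala)_{hG}\xrightarrow{\alpha_\cala}\bfK(\cala\rtimes G)\to\lim_J\bfK(\cala_{\Omega^J}\rtimes G)\simeq(\bfK(\cala)\wedge\IS')_{hG},
\end{equation}
which is induced by the unit $\IS\to\IS'$. It suffices to find a retraction of this unit in spectra with $G$-action, that is, in local systems of spectra on $BG$.

Let $\iota\colon\mathbb I\to\IS$ be the fiber of $\IS\to\IS^\Omega$. Then the fiber of $\IS\to\IS'$ is $\iota^{\wedge(n+1)}$. The map $\iota$ is null on underlying spectra, since evaluation at a point of $\Omega$ is a retraction of $\IS\to\IS^\Omega$. The space $BG$ is covered by $n+1$ open sets whose inclusions are nullhomotopic, and $\iota$ is null over each of them. If two maps are null over two open sets, then their smash product is null over the union. Hence $\iota^{\wedge(n+1)}$ is null over $BG$, and the retraction exists.
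\end{proof}

\subsection{Higher signatures}

Let $\bfk$ be the connective cover of $\bfK$, and let $\bfL^s$ be symmetric $L$-theory, both applied to idempotent completions. We use the following known facts.
\begin{itemize}
\item For an additive category with duality, $\bfk$ carries a natural action of the group $C_2$ of order two, and there is a natural map $\Xi\colon\bfL^s\to\bfk^{tC_2}$ to the Tate construction~\cite{CDH2,WW}.
\item The map $\Xi\colon\bfL^s(\IZ)\to\bfk(\IZ)^{tC_2}$ is a $2$-adic equivalence~\cite{CDH3}. The groups $L^s_*(\IZ)$ are finitely generated, so this map is rationally injective on homotopy groups.
\item The Novikov Conjecture for $G$ holds if the assembly map $BG_+\wedge\bfL^s(\IZ)\to\bfL^s(\IZ G)$ is rationally injective~\cite[\S24]{Ranicki}. The choice of decoration, and of quadratic or symmetric $L$-theory, is irrelevant rationally.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{the:main}~\ref{main:novikov}]
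Let $\cala$ be the category of finitely generated free abelian groups, with the trivial $G$-action and its standard duality. For a profinite $G$-space $X$ and a $G$-set $Y$, the category $\cala_X[Y]\rtimes G$ inherits a duality, naturally in $X$ and $Y$. The equivalence~\eqref{eq:profinite} respects the resulting $C_2$-actions, where $C_2$ acts trivially on $\IS^X$. This is clear for finite $X$ and passes to the colimit.

The spectrum $\bfK(\IZ)$ is connective. By~\ref{main:iso} and~\eqref{eq:profinite} so are all the spectra $\bfK(\cala_{\Omega^J}\rtimes G)$. Therefore~\eqref{eq:descent} can be formed with $\bfk$ in place of $\bfK$, and it is then a sequence of spectra with $C_2$-action. The retraction $\IS'\to\IS$ is equivariant for the trivial $C_2$-action. Hence the assembly map $BG_+\wedge\bfk(\IZ)\to\bfk(\IZ G)$ has a $C_2$-equivariant left inverse.

By naturality of $\Xi$, the composite of the $L$-theoretic assembly map with $\Xi\colon\bfL^s(\IZ G)\to\bfk(\IZ G)^{tC_2}$ is
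\[
BG_+\wedge\bfL^s(\IZ)\to BG_+\wedge\bfk(\IZ)^{tC_2}\to\bigl(BG_+\wedge\bfk(\IZ)\bigr)^{tC_2}\to\bfk(\IZ G)^{tC_2}.
\]
The first map is rationally injective, because a rationally injective map of spectra is rationally split injective. The second is an equivalence, because $\Sigma^\infty BG_+$ is a finite spectrum when $H_*(G;\IZ)$ is finitely generated. The third has a left inverse by the previous paragraph. So the $L$-theoretic assembly map is rationally injective. This completes the proof of the Main Theorem~\ref{the:main}.
\end{proof}

\section{The scope of the method}\label{sec:scope}

\begin{remark}[Bounded $K$-theory]
Let $\cala$ be an additive category, and let $G$ act on $\prod_G\cala$ by right translation. Any point $\omega\in\Omega$ makes this category $\Omega$-linear: a function $f$ acts on the factor with index $g$ by the scalar $f(g^{-1}\omega)$. For finitely generated $G$ the crossed product $(\prod_G\cala)\rtimes G$ is the category of objects over $G$ with morphisms of bounded propagation. So Theorem~\ref{the:main}~\ref{main:iso} identifies the bounded $K$-theory of every finitely generated group with $\bfK(\prod_G\cala)_{hG}$. The proofs by descent in~\cite{CG,RTY} need a computation of this kind, and obtain it from geometric hypotheses.
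\end{remark}

\begin{remark}[What is not proved]
The space $\Omega$ cannot be replaced by a point, because of finite subgroups and Nil-terms. We prove nothing about surjectivity for constant coefficients, so the Farrell--Jones Conjecture is not settled here. The finiteness hypotheses in Theorem~\ref{the:main}~\ref{main:novikov} enter only in Section~\ref{sec:proof}. An $L$-theoretic version of Proposition~\ref{pro:null} should remove them, but this would require a self-dual transfer, which we have not constructed. Finally, the random covers of Section~\ref{sec:covers} are not invariant under compact subgroups. For this reason we do not treat the family of finite subgroups, or Hecke algebras of non-discrete groups.
\end{remark}

\end{document}
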